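\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fr}{\mathfrak r}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathsf V}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Ind}{\operatorname{Ind}}
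\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Exact Range of Localization for Parabolic W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact set of parameters for which the localization theorem of
Dodd and Kremnizer holds, for every nilpotent element and every parabolic
subgroup of a complex semisimple group. Exactness of global sections is
decided by Levi subgroups of relative rank one, and the only further
obstruction is the vanishing of a Goldie rank polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected complex semisimple group with Lie algebra
$\g$. The theorem of Beilinson and Bernstein \cite{BB} identifies modules
over a regular central quotient of $U(\g)$ with twisted $D$-modules on the
flag variety. Dodd and Kremnizer \cite{DK} carried this over to the finite
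W-algebra of a nilpotent element $e$ (see also \cite{Gi}). They quantize
the preimage in $T^*(G/B)$ of the Slodowy slice at $e$, and prove that
global sections are an equivalence when the parameter is in the
Beilinson--Bernstein range.

The same construction can be made on $T^*(G/P)$, for a parabolic subgroup
$P$ with Levi factor $L$. It gives a sheaf of algebras on the parabolic
Slodowy variety, depending on a character $\lambda$ of $\operatorname{Lie}L$.
Its global sections form the parabolic W-algebra $\W_\lambda$.
Localization on $G/P$ implies localization on every slice \cite{HKM,L2},
but a slice can satisfy localization at many more parameters. Losev
\cite{L2} found the exact range in type A, where these spaces are quiver
varieties, and observed that it is not known in general
\cite[\S1.4]{L2}.

In this paper we determine that range for all $G$, $P$ and $e$. The answer
is given by two closed $G$-stable subsets $E_P(\lambda)$ and $S(\lambda)$
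of the nilpotent cone, neither of which depends on $e$. Our main result,
Theorem \ref{main} together with Corollary \ref{derived}, says that
\[
\begin{aligned}
\Gamma\text{ is exact}&\iff e\notin E_P(\lambda),\\
\Gamma\text{ is an equivalence}&\iff e\notin E_P(\lambda)\cup S(\lambda),\\
R\Gamma\text{ is an equivalence}&\iff e\notin S(\lambda).
\end{aligned}
\]
The set $E_P(\lambda)$ is a union of varieties induced from the Levi
subgroups that contain $L$ with relative rank one. To describe
$S(\lambda)$, translate $\lambda$ far into a chamber whose closure contains
$\Re\lambda$. There the global differential operators form a quotient of
$U(\g)$ with finitely many primitive ideals, and $S(\lambda)$ is the union
of the associated varieties of those whose Goldie rank polynomial vanishes
at $\lambda+\rho_L$. Both sets are obtained by a finite computation from
Kazhdan--Lusztig polynomials and the Springer correspondence. We evaluate
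them for $e=0$, for $P=B$, and for minimal parabolics in simply laced types.
The case $P=B$ shows that, for simple $\g$ and non-regular $e$, the range
in \cite{DK} cannot be enlarged.

We fall short of one natural statement. Losev conjectures
\cite[Conjectures 1.3.2 and 1.3.4]{L2} that the parameters at which
localization fails are described by hyperplanes. We prove that the failure
of exactness always reduces to relative rank one, and we get hyperplanes
for the full problem in the three families just mentioned. We do not prove
that $\{\lambda:e\in S(\lambda)\}$ is always a union of hyperplanes.

The closest earlier work is \cite{L2}. The exactness theorems there and in
\cite{MN} give sufficient conditions. Testing localization with
translation bimodules is a standard method \cite{BPW,BL}, and so is
crossing the walls between resolutions one at a time \cite{BL,L2}. The
Casimir argument in Lemma \ref{fair} is Vogan's \cite[\S8]{V}. The cases
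$e=0$ and $P=B$ may well be known to experts.

\section{Parabolic W-algebras and Whittaker Modules}

Write $U=U(\g)$, and identify $\g$ with $\g^*$ by the Killing form. Fix a
maximal torus $H$ with root system $\Phi$ and Weyl group $W$, and a Levi
subgroup $L\supset H$. Choose positive roots $\Phi_L^+$ for $L$, with
simple roots $\Pi_L$ and half sum $\rho_L$. For $\xi\in\h^*$ put
$\xi_\alpha=\langle\xi,\alpha^\vee\rangle$. Let
\[
\fc=\{\lambda\in\h^*:\lambda_\alpha=0\text{ for all }\alpha\in\Phi_L\},
\]
and let $\Lambda\subset\fc$ be the character lattice of $L$.

Let $P$ be a parabolic subgroup with Levi factor $L$. We write $\Phi_P$ for
the roots of $\g/\mathfrak p$ and $\rho_P$ for their half sum, and we call
the roots in $\Phi_L^+\cup\Phi_P$ positive. For $\eta\in\Lambda$, the line
bundle $\cO(\eta)=G\times^P\C_\eta$ on $G/P$ is ample exactly when
$\eta_\alpha>0$ for all $\alpha\in\Phi_P$. As $P$ varies, these
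inequalities define the chambers of a hyperplane arrangement in
$\fc_{\mathbb R}$. (With this convention, the anti-dominant weights of
\cite{DK} are called dominant.)

For $\lambda\in\fc$ let $\D_\lambda$ be the sheaf of differential operators
on $G/P$ twisted by $\lambda-\rho_P$, and let $A_\lambda=\Gamma(\D_\lambda)$.
The sheaf $\D_\lambda$ has no higher cohomology. The algebra $A_\lambda$ is
a noetherian domain, and the centre of $U$ acts on it by the infinitesimal
character
\[
\mu=\lambda+\rho_L .
\]
We keep this meaning of $\mu$ throughout. We will use the following fact,
see \cite[\S7.3]{LMM} and \cite[\S3.3]{BPW}: \emph{the algebra $A_\lambda$,
with its $G$-action and the map $U\to A_\lambda$, depends only on $L$ and
$\lambda$, and not on $P$.} The map $U\to A_\lambda$ need not be surjective.

A Harish-Chandra bimodule is a finitely generated $U$-bimodule $B$ whose
adjoint action is locally finite; $A_\lambda$ is an example. Its associated
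variety $\V(B)\subset\g^*$ is $G$-stable. It equals the associated variety
of the quotient of $U$ by the left, or by the right, annihilator of $B$.
For an ideal $I\subset A_\lambda$ we put $Z(I)=\V(A_\lambda/I)$. This is
the union of the $Z(I')$ over the primes $I'\supset I$.

Now fix a nilpotent element $e$, and let $M$, $\m$, $\chi$ be the unipotent
group, its Lie algebra and the character that define the finite W-algebra
\cite{GG}. For $e=0$ the group $M$ is trivial. Put
$\m_\chi=\{x-\chi(x):x\in\m\}$ and $Q=U/U\m_\chi$. A module is
\emph{Whittaker} if $\m_\chi$ acts locally nilpotently on it. By Skryabin's
theorem \cite[\S6]{GG}, a Whittaker module is generated by the vectors that
$\m_\chi$ kills. Moreover, the category $\Wh(A_\lambda)$ of Whittaker
$A_\lambda$-modules is equivalent to the category of modules over
$\W_\lambda=(A_\lambda\otimes_UQ)^M$. We recall from \cite[\S4]{Gi} and
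\cite[\S3]{L1} the

\begin{lem}\label{whit}
Let $B$ be a Harish-Chandra bimodule. Then $\Tor_i^U(B,Q)=0$ for $i>0$, and
$B\otimes_UQ=0$ if and only if $e\notin\V(B)$.
\end{lem}

In particular, $A_\lambda/I$ has a nonzero Whittaker module if and only if
$e\in Z(I)$.

Let $\Wh(\D_\lambda)$ be the category of quasi-coherent $\D_\lambda$-modules
with an $M$-equivariant structure whose derivative is the action of
$\m_\chi$. It is a full subcategory of all $\D_\lambda$-modules, closed
under subquotients, and the cohomology groups of its objects are Whittaker
modules.

\begin{defn}
We say that \emph{localization holds} for $(P,e,\lambda)$ if
$\Gamma:\Wh(\D_\lambda)\to\Wh(A_\lambda)$ is an equivalence.
\end{defn}

Hamiltonian reduction identifies $\Wh(\D_\lambda)$ with the
$\C^*$-equivariant modules over the quantized parabolic Slodowy variety,
compatibly with global sections; see \cite{DK} for $P=B$ and \cite{HKM} in
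general. So this is the localization statement of \cite{DK}. Passing to
noetherian objects gives the version for coherent modules. Apart from
Corollary \ref{derived}, our proofs use only the Whittaker description.

\section{Differential Operators and Translation}

Call $\nu\in\lambda+\Lambda$ \emph{deep} for $P$ if $\nu-\lambda$ is ample
and $\Re(\nu+\rho_L)_\alpha>0$ for all $\alpha\in\Phi_P$. Fix such a $\nu$.
By \cite{BB}, $\D_\nu$-modules have no higher cohomology, and
\[
\Gamma_\nu(\M)=\Gamma(\cO(\nu-\lambda)\otimes\M)
\]
is an equivalence from $\D_\lambda$-modules to $A_\nu$-modules. It
identifies the Whittaker subcategories.

For $\kappa,\kappa'\in\lambda+\Lambda$ put
$\D_{\kappa,\kappa'}=\cO(\kappa-\kappa')\otimes\D_{\kappa'}$ and
$A_{\kappa,\kappa'}=\Gamma(\D_{\kappa,\kappa'})$. The $A_{\kappa,\kappa'}$
are Harish-Chandra bimodules, and composing operators multiplies them. The
inverse of $\Gamma_\nu$ is $\D_{\lambda,\nu}\otimes_{A_\nu}-$. Everything
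will be controlled by the two ideals
\[
\fa=A_{\nu,\lambda}A_{\lambda,\nu}\subset A_\nu,\qquad
\fb=A_{\lambda,\nu}A_{\nu,\lambda}\subset A_\lambda .
\]
We write $\fa_P$ and $\fb_P$ when $P$ varies.

A \emph{Harish-Chandra sheaf} is a weakly $G$-equivariant coherent
$\D_\lambda$-module $\F$. The difference of the two actions of $\g$ on $\F$
gives a right $U$-action commuting with $\D_\lambda$. The groups $H^i(\F)$
are then Harish-Chandra bimodules, and $\F\otimes_UQ$ lies in
$\Wh(\D_\lambda)$. We have
\begin{equation}\label{basechange}
H^i(\F\otimes_UQ)=H^i(\F)\otimes_UQ .
\end{equation}
Indeed, tensor $\F$ with the Chevalley--Eilenberg resolution
$U\otimes\bigwedge^\bullet\m$ of $Q$. The result is a resolution of
$\F\otimes_UQ$, as one sees by applying $\Gamma_\nu$ and Lemma \ref{whit}.
Its hypercohomology spectral sequence has terms $\Tor_p^U(H^i(\F),Q)$, which
vanish for $p>0$.

\begin{prop}\label{ideals}
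\begin{enumerate}
\item The ideal $\fb$ kills $H^i(\M)$ for every $\D_\lambda$-module $\M$ and
every $i>0$. The variety $Z(\fb)$ is the union of the $\V(H^i(\F))$, over
all $i>0$ and all Harish-Chandra sheaves $\F$.
\item The functor $\Gamma$ is exact on $\Wh(\D_\lambda)$ if and only if
$e\notin Z(\fb)$.
\item Suppose that $e\notin Z(\fb)$. For $\M\in\Wh(\D_\lambda)$ we have
$\Gamma(\M)=0$ if and only if $\fa\,\Gamma_\nu(\M)=0$. Localization holds if
and only if $e\notin Z(\fa)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $x\in A_{\lambda,\nu}$ and $y\in A_{\nu,\lambda}$, the action of $xy$
on $H^i(\M)$ factors through $H^i(\cO(\nu-\lambda)\otimes\M)=0$. This gives
the first claim and one inclusion. For the other inclusion let
$V=H^0(\cO(\nu-\lambda))\subset A_{\nu,\lambda}$. Since $V$ generates
$\cO(\nu-\lambda)$, multiplication is a surjection of Harish-Chandra sheaves
\begin{equation}\label{surj}
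\D_{\lambda,\nu}\otimes V\longrightarrow\D_\lambda .
\end{equation}
Its cokernel on global sections maps onto $A_\lambda/\fb$, and it embeds in
$H^1$ of the kernel of \eqref{surj}.

(2) If $e\notin Z(\fb)$, the higher cohomology groups of an object of
$\Wh(\D_\lambda)$ are Whittaker $A_\lambda/\fb$-modules, so they vanish.
Conversely, suppose that $\Gamma$ is exact. Apply $\Gamma(-\otimes_UQ)$ to
\eqref{surj}. By \eqref{basechange} we get $(A_\lambda/\fb)\otimes_UQ=0$,
so $e\notin Z(\fb)$.

(3) Put $N=\Gamma_\nu(\M)$. It is a quotient of a sum of copies of
$A_\nu\otimes_UQ$, so $\M$ is a quotient of a sum of copies of
$\D_{\lambda,\nu}\otimes_UQ$. Exactness and \eqref{basechange} give
$\Gamma(\M)=A_{\lambda,\nu}N$, and hence
\begin{equation}\label{aN}
A_{\nu,\lambda}\,\Gamma(\M)=\fa N .
\end{equation}
A section of $\M$ killed by $V$ is zero, because $V$ generates
$\cO(\nu-\lambda)$. So $\Gamma(\M)=0$ if and only if $\fa N=0$. Thus
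$\Gamma$ is conservative if and only if $A_\nu/\fa$ has no nonzero Whittaker
module, that is, $e\notin Z(\fa)$.

Finally, $\Gamma$ has the left adjoint $\D_\lambda\otimes_{A_\lambda}-$. The
unit of the adjunction is an isomorphism on $A_\lambda\otimes_UQ$ by
\eqref{basechange}. Every object of $\Wh(A_\lambda)$ has a presentation by
sums of copies of this module, so the unit is always an isomorphism. Hence
$\Gamma$ is an equivalence exactly when it is conservative.
\end{proof}

\begin{lem}\label{morita}
There is a bijection between the primes $J\not\supset\fa$ of $A_\nu$ and the
primes $I\not\supset\fb$ of $A_\lambda$, under which $Z(J)=Z(I)$.
\end{lem}

\begin{proof}
The bijection is the one attached to any Morita context
\cite[Theorem 3.6.2]{MR}, namely
$I=\{a:A_{\nu,\lambda}\,a\,A_{\lambda,\nu}\subset J\}$. Consider the
Harish-Chandra bimodule
\[
B=A_{\lambda,\nu}/\{x:A_{\nu,\lambda}x\subset J\}.
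\]
Its left annihilator in $A_\lambda$ is $I$. Its right annihilator in $A_\nu$
is $\{c:\fa c\subset J\}$, which equals $J$. Therefore $Z(I)=\V(B)=Z(J)$.
\end{proof}

We say that $\lambda$ is \emph{weakly fair} for $P$ if
$\Re\lambda_\alpha\ge0$ for all $\alpha\in\Phi_P$. Every $\lambda$ is weakly
fair for at least one parabolic with Levi factor $L$.

\begin{lem}\label{fair}
\begin{enumerate}
\item If $\lambda$ is weakly fair for $P$, then $\D_\lambda$-modules have no
higher cohomology, and $\fb=A_\lambda$.
\item If $-\lambda$ is weakly fair for $P$, then the only $G$-stable left
ideals of $\D_\lambda$ are $0$ and $\D_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma\ne0$ be a sum of positive roots that is dominant for $L$. If
$\lambda$ is weakly fair, then
\begin{equation}\label{casimir}
\Re\bigl[(\mu+\gamma,\mu+\gamma)-(\mu,\mu)\bigr]
=2\Re(\lambda,\gamma)+2(\rho_L,\gamma)+(\gamma,\gamma)>0 .
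\end{equation}

(1) Put $\eta=\nu-\lambda$ and $V=H^0(\cO(\eta))$. The bundle
$\cO(\eta)\otimes V^*$ has an equivariant filtration that starts with $\cO$.
Its other subquotients are the bundles $\mathcal E_\gamma$ attached to
irreducible $L$-modules with highest weights $\gamma$ as above. For a
$\D_\lambda$-module $\M$, the sheaf of $\g$-modules
$\mathcal E_\gamma\otimes\M$ has infinitesimal character $\mu+\gamma$. (It
is the direct image from $G/B$ of the pullback of $\M$ twisted by
$\cO(\gamma)$.) By \eqref{casimir}, the Casimir element splits $\M$ off
$\cO(\eta)\otimes\M\otimes V^*$ as a sheaf of vector spaces. The latter has
no higher cohomology, so neither does $\M$. By Proposition \ref{ideals}(1),
$Z(\fb)$ is empty.

(2) A $G$-stable left ideal is also stable under right multiplication by
$\g$, and it is determined by its fibre at the base point. After applying
the antipode, the fibre of $\D_\lambda$ is the generalized Verma module
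$U\otimes_{U(\mathfrak p)}\C_{\rho_P-\lambda}$. A proper nonzero submodule
would contain an irreducible $L$-module killed by the nilradical of
$\mathfrak p$, with highest weight $\rho_P-\lambda+\gamma$ for some $\gamma$
as above. Then $-\lambda+\rho_L+\gamma$ and $-\lambda+\rho_L$ would define
the same infinitesimal character. This contradicts \eqref{casimir} for
$-\lambda$.
\end{proof}

\section{Goldie Rank Polynomials}

Let $\Phi_\mu=\{\alpha:\mu_\alpha\in\Z\}$ be the integral root system, with
Weyl group $W_\mu$. It depends only on $\lambda+\Lambda$. For any $P$, the
set $\Pi_L$ consists of simple roots of $\Phi_\mu$.

Let $J\subset U$ be a primitive ideal with the regular infinitesimal
character $\nu+\rho_L$. Write $Z(J)=\V(U/J)$, and let $\tau(J)$ be its
$\tau$-invariant, a set of simple roots of $\Phi_\mu$. Choose a simple
highest weight module $L_J$ with annihilator $J$. It has Gelfand--Kirillov
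dimension $d=\frac12\dim Z(J)$. Let $\Theta$ be the coherent family of
virtual modules with $\Theta(\nu+\rho_L)=[L_J]$. We use the following
classical results, for which see \cite{Jo1,Jo2,BV,Ja,BoB}.

\begin{itemize}
\item[(G1)] The constituents of $\Theta(\xi)$ have Gelfand--Kirillov
dimension at most $d$. The multiplicity of $\Theta(\xi)$ in dimension $d$ is
$q_J(\xi)$, for a homogeneous polynomial $q_J$ of degree $|\Phi|/2-d$. Up to
a scalar, $q_J$ is the Goldie rank polynomial of $J$.
\item[(G2)] Let $\mathbb O$ be a nilpotent orbit. The $q_J$ with
$Z(J)=\overline{\mathbb O}$ are linearly independent. They span the sum of
those special representations of $W_\mu$, realized in lowest degree in
$\C[\h^*]$, that generate the Springer representation of $\mathbb O$ under
$W$.
\item[(G3)] For a simple root $\alpha$ of $\Phi_\mu$, the
$s_\alpha$-anti-invariant part of this space is spanned by the $q_J$ with
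$\alpha\in\tau(J)$. Suppose that $\xi\in\mu+\Lambda$ is nonnegative on the
positive coroots of $\Phi_\mu$. Then $q_J(\xi)=0$ if and only if
$\xi_\alpha=0$ for some $\alpha\in\tau(J)$.
\item[(G4)] The map $U\to A_\nu$ is surjective. The prime ideals of $A_\nu$
are the images of the $J$ with $\Pi_L\subset\tau(J)$.
\end{itemize}

Explicitly, write $[L_J]=\sum_wa_w[M_w]$, where $M_w$ is the Verma module
with highest weight $w(\nu+\rho_L)-\rho$. The $a_w$ are values of
Kazhdan--Lusztig polynomials, up to sign. Joseph's formula says that
$q_J(\xi)$ is proportional to
$\sum_wa_w\langle w\xi,\rho^\vee\rangle^{|\Phi|/2-d}$.

\begin{prop}\label{goldie}
Suppose that $\lambda$ is weakly fair for $P$, and let $J$ be a prime ideal
of $A_\nu$. Then $J\supset\fa$ if and only if $q_J(\mu)=0$.
\end{prop}

\begin{proof}
Let $\M$ be the $\D_\lambda$-module with $\Gamma_\nu(\M)=L_J$, and let
$p:G/B\to G/P$ be the projection. The classes
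\[
\sum_i(-1)^i\bigl[H^i(G/B,\cO(\xi-\mu)\otimes p^*\M)\bigr]
\]
form a coherent family in $\xi$. Since $Rp_*\cO=\cO$, its value at
$\nu+\rho_L$ is $[L_J]$, so this family is $\Theta$. By Lemma \ref{fair}(1),
its value at $\mu$ is the class of the module $N=\Gamma(\M)$.

Now apply Proposition \ref{ideals}(3) with $e=0$. If $J\supset\fa$, then
$N=0$, and so $q_J(\mu)=0$. Otherwise $L_J=\fa L_J=A_{\nu,\lambda}N$ by
\eqref{aN}. The bimodule $A_{\nu,\lambda}$ is generated as a right
$U$-module by a finite-dimensional $G$-stable subspace $V'$. So $L_J$ is a
quotient of $V'\otimes N$, and $N$ has Gelfand--Kirillov dimension at least
$d$. By (G1) we get $q_J(\mu)>0$.
\end{proof}

Away from the weakly fair range we will count prime ideals instead. Put
\[
\begin{aligned}
n(\lambda,e)&=\#\{I\subset A_\lambda\text{ prime}:e\in Z(I)\},\\
N(\lambda,e)&=\#\{J\subset A_\nu\text{ prime}:e\in Z(J)\}.
\end{aligned}
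\]

\begin{lem}\label{count}
The numbers $n(\lambda,e)$ and $N(\lambda,e)$ do not depend on $P$ or on
$\nu$. If $e\notin Z(\fb_P)$, then $e\notin Z(\fa_P)$ if and only if
$n(\lambda,e)=N(\lambda,e)$.
\end{lem}

\begin{proof}
The first number depends only on $A_\lambda$ and the map from $U$. By
(G2)--(G4), the second is the dimension of the $W_L$-anti-invariants in the
sum of the spaces (G2) over all orbits with $e\in\overline{\mathbb O}$. This
description involves only $\Phi_\mu$, $L$ and $e$.

Suppose that $e\notin Z(\fb_P)$. Then no prime counted by $n(\lambda,e)$
contains $\fb_P$. By Lemma \ref{morita}, $n(\lambda,e)$ is the number of
primes $J\not\supset\fa_P$ with $e\in Z(J)$. It equals $N(\lambda,e)$ exactly
when no prime $J\supset\fa_P$ has $e\in Z(J)$.
\end{proof}

\section{Exactness}

A \emph{wall} is a Levi subgroup $K\supset L$ whose semisimple rank is one
more than that of $L$. Each root $\alpha\notin\Phi_L$ belongs to exactly one
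wall $K(\alpha)$. For $\alpha\in\Phi_K\cap\Phi_P$, the linear forms
$\lambda\mapsto\lambda_\alpha$ on $\fc$ are positive multiples of one
another.

The preceding sections apply to the variety $K/(P\cap K)$, and we mark the
resulting objects with a superscript $K$. Shifting $\lambda$ by a character
of $\mathfrak k$ changes neither the ideals nor their associated varieties,
so we suppress such shifts. Let $R$ be a parabolic subgroup with Levi factor
$K$ and nilradical $\mathfrak u_R$. For a closed union $Y$ of nilpotent
$K$-orbits, put $\Ind_KY=G\cdot(Y+\mathfrak u_R)$. This set is closed and
independent of $R$ \cite{LS}.

\begin{defn}\label{defE}
Let $\partial_K(\lambda)$ be the union of the $Z(I)$ over the nonzero prime
ideals $I\subset A^K_\lambda$. Put
\[
E_P(\lambda)=\bigcup_{\alpha\in\Phi_P,\ \Re\lambda_\alpha<0}
\Ind_{K(\alpha)}\partial_{K(\alpha)}(\lambda).
\]
\end{defn}

The sets $\partial_K(\lambda)$ are computed by Goldie rank polynomials for
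$K$. Choose $\nu$ deep for a parabolic of $K$ for which $\lambda$ is weakly
fair. Lemmas \ref{morita} and \ref{fair}(1) and Proposition \ref{goldie} give
\begin{equation}\label{partial}
\partial_K(\lambda)=\bigcup\,\{Z(J):0\ne J\subset A_\nu^K\text{ prime},\
q_J(\mu)\neq0\}.
\end{equation}

The goal of this section is the

\begin{thm}\label{exact}
For every $P$ and $\lambda$ we have $Z(\fb_P)=E_P(\lambda)$.
\end{thm}

We first treat a single wall, and then see what happens on crossing it.

\begin{lem}\label{rankone}
If $-\lambda$ is weakly fair for $P\cap K$, then
$Z(\fb^K)=\partial_K(\lambda)$.
\end{lem}

\begin{proof}
We drop the superscript $K$. Let $I\subset A_\lambda$ be a nonzero ideal. It
is stable under the group, so $\D_\lambda I=\D_\lambda$ by Lemma
\ref{fair}(2). Applying the exact functor $\Gamma_\nu$ gives
$A_{\nu,\lambda}I=A_{\nu,\lambda}$. Hence $\fb=\fb I\subset I$, and
$\partial_K(\lambda)\subset Z(\fb)$.

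For the reverse inclusion it is enough to show that $\fb\ne0$. For a
Harish-Chandra sheaf $\F$ with a good filtration, $\V(H^i(\F))$ lies in the
support of $H^i(\gr\F)$. For $i>0$ this support lies in the locus where the
moment map of the cotangent bundle has fibres of positive dimension. The
moment map is generically finite onto its image $\V(A_\lambda)$. So
$Z(\fb)\ne\V(A_\lambda)$ by Proposition \ref{ideals}(1).
\end{proof}

\begin{prop}\label{cross}
Let $P$ and $P'$ be the two parabolics with Levi factor $L$ inside a
parabolic $R$ whose Levi factor is a wall $K$. Suppose that $\lambda$ is
weakly fair for $P'\cap K$. Then
\[
Z(\fb_P)=Z(\fb_{P'})\cup\Ind_K\partial_K(\lambda).
\]
\end{prop}

\begin{proof}
The parabolics $P\cap K$ and $P'\cap K$ are opposite, so Lemma \ref{rankone}
applies to $P\cap K$. Write $Y=\Ind_K\partial_K(\lambda)$, and let
$\pi:G/P\to G/R$ and $\pi':G/P'\to G/R$ be the projections.

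Since $G/P=G\times^R(R/P)$, the sheaf $\cR=\pi_*\D_\lambda$ is the quantum
Hamiltonian reduction of $\D_G\otimes A^K_\lambda$ by $R$. Also
$R^i\pi_*\D_\lambda=0$ for $i>0$. The algebra $A_\lambda^K$ is the same for
$P\cap K$ and $P'\cap K$. So $\pi'$ yields the same sheaf of algebras $\cR$,
with the same $G$-action and the same map from $U$. Let $E_R$ be the union of
the $\V(H^i(\mathcal G))$, over all $i>0$ and all weakly equivariant coherent
$\cR$-modules $\mathcal G$.

\emph{Step 1: $E_R\subset Z(\fb_P)\cap Z(\fb_{P'})$.}
Each $\mathcal G$ is a quotient of a module
$\mathcal G_0=\cR\otimes_{\cO}\mathcal L\otimes V$, where $\mathcal L$ is an
equivariant line bundle and $V$ is a finite-dimensional $G$-module. We have
$\mathcal G_0=R\pi_*(\D_\lambda\otimes_{\cO}\pi^*\mathcal L\otimes V)$. So
$\V(H^i(\mathcal G_0))\subset Z(\fb_P)$ for $i>0$, by Proposition
\ref{ideals}(1). The long exact sequence and descending induction on $i$
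give the same inclusion for $\mathcal G$. The argument for $P'$ is identical.

\emph{Step 2: $Z(\fb_{P'})\subset E_R$ and $Z(\fb_P)\subset E_R\cup Y$.}
Let $\F$ be a Harish-Chandra sheaf on $G/P$. Each $R^i\pi_*\F$ is a weakly
equivariant coherent $\cR$-module. Equivariant sheaves on a homogeneous
space are flat, so its fibre at the base point is
\[
F^i=H^i(R/P,\F|_{R/P}).
\]
Here $\F|_{R/P}$ is a $\D^K_\lambda$-module. The same holds for $P'$, and in
that case $F^i=0$ for $i>0$ by Lemma \ref{fair}(1). The Leray spectral
sequence then gives the first inclusion.

For $P$ and $i>0$, the ideal $\fb^K$ kills $F^i$, by Proposition
\ref{ideals}(1). Choose an $R$-stable good filtration on the right
$U$-module $F^i$. The left and right actions of $\fr$ differ by the
derivative of the $R$-action, so they agree on $\gr F^i$. Hence $\gr F^i$ is
supported on the elements of $\g^*$ whose restriction to $\fr$ lies in
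$Z(\fb^K)$. This set is $\partial_K(\lambda)+\mathfrak u_R$. The induced
filtration on $R^i\pi_*\F$ now shows that
$\V(H^j(R^i\pi_*\F))\subset Y$ for all $j$. The Leray spectral sequence gives
the second inclusion.

\emph{Step 3: $Y\subset Z(\fb_P)$.}
By the Poincar\'e--Birkhoff--Witt theorem, the fibre of
$\pi_*\D_{\kappa,\kappa'}$ at the base point is
\[
F_{\kappa,\kappa'}=A^K_{\kappa,\kappa'}\otimes_{U(\fr)}U .
\]
The bimodules for $K$ act on these spaces on the left, and the bimodules for
$G$ act on the right. The two actions commute, and
$F_{\kappa,\kappa'}=A^K_{\kappa,\kappa'}F_{\kappa',\kappa'}$. Therefore
\[
F_{\lambda,\lambda}\,\fb_P\subset F_{\lambda,\nu}A_{\nu,\lambda}
=A^K_{\lambda,\nu}F_{\nu,\nu}A_{\nu,\lambda}
\subset A^K_{\lambda,\nu}A^K_{\nu,\lambda}F_{\lambda,\lambda}
=\fb^KF_{\lambda,\lambda}.
\]
So $\fb_P$ kills the right module $(A^K_\lambda/\fb^K)\otimes_{U(\fr)}U$. The
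associated variety of this module is $\partial_K(\lambda)+\mathfrak u_R$.
Since $Z(\fb_P)$ is $G$-stable, it contains $Y$.

The three steps give $Z(\fb_{P'})=E_R$ and $Z(\fb_P)=E_R\cup Y$.
\end{proof}

\begin{proof}
(of Theorem \ref{exact}) Choose $P^+$ for which $\lambda$ is weakly fair, and
a minimal gallery of chambers $P=P_0,P_1,\dots,P_r=P^+$. It crosses each wall
separating $P$ from $P^+$ exactly once. If $K_i$ is the wall between
$P_{i-1}$ and $P_i$, then $P_i\cap K_i=P^+\cap K_i$, so Proposition
\ref{cross} applies. Since $Z(\fb_{P^+})$ is empty by Lemma \ref{fair}(1), we
obtain
\[
Z(\fb_P)=\bigcup_i\Ind_{K_i}\partial_{K_i}(\lambda).
\]
Every wall occurring in Definition \ref{defE} is among the $K_i$. On each of
the remaining $K_i$, both $\lambda$ and $-\lambda$ are weakly fair. For those,
$\partial_{K_i}(\lambda)$ is empty by Lemmas \ref{fair}(1) and \ref{rankone}.
\end{proof}

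\section{Localization for Parabolic W-Algebras}

We can now put the pieces together. Choose a parabolic $P^+$ with Levi factor
$L$ for which $\lambda$ is weakly fair, and choose $\nu^+$ deep for $P^+$. Put
\[
S(\lambda)=\bigcup\,\{Z(J):J\subset A_{\nu^+}\text{ prime},\
q_J(\lambda+\rho_L)=0\}.
\]

\begin{thm}\label{main}
Let $P$ be any parabolic subgroup with Levi factor $L$, let $e$ be any
nilpotent element, and let $\lambda\in\fc$.
\begin{enumerate}
\item The functor $\Gamma:\Wh(\D_\lambda)\to\Wh(A_\lambda)$ is exact if and
only if $e\notin E_P(\lambda)$.
\item Localization holds for $(P,e,\lambda)$ if and only if
$e\notin E_P(\lambda)\cup S(\lambda)$.
\item We have $e\notin S(\lambda)$ if and only if
$n(\lambda,e)=N(\lambda,e)$. In particular, $S(\lambda)$ does not depend on
the choice of $P^+$ and $\nu^+$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{ideals}(2) together with Theorem \ref{exact}.
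By Proposition \ref{goldie} we have $S(\lambda)=Z(\fa_{P^+})$, and
$Z(\fb_{P^+})$ is empty. So Lemma \ref{count} for $P^+$ gives (3).

An equivalence is exact, so in (2) we may assume that $e\notin E_P(\lambda)$.
By Proposition \ref{ideals}(3) and Lemma \ref{count} for $P$, localization
then holds if and only if $n(\lambda,e)=N(\lambda,e)$. Now apply (3).
\end{proof}

For parabolic Slodowy varieties, Losev shows that $R\Gamma$ is an equivalence
of bounded derived categories if and only if $\W_\lambda$ has finite global
dimension \cite[\S1.5]{L2}. Using this we obtain

\begin{cor}\label{derived}
For any $P$, the following are equivalent: $R\Gamma$ is an equivalence;
$\W_\lambda$ has finite global dimension; $e\notin S(\lambda)$.
\end{cor}

\begin{proof}
The algebra $\W_\lambda$ does not depend on $P$, so we may take $P=P^+$. Then
$\Gamma$ is exact, and $R\Gamma$ is an equivalence if and only if $\Gamma$ is.
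\end{proof}

In the rest of the section we make the criterion explicit in some families.

\begin{cor}\label{zero}
For $e=0$, localization holds if and only if $\mu_\alpha\notin\Z_{\le0}$ for
all $\alpha\in\Phi_P$. The set $S(\lambda)$ is empty if and only if $\mu$ is
regular.
\end{cor}

\begin{proof}
The condition in the first sentence is sufficient by \cite{BB}. The unique
maximal ideal of $A_{\nu^+}$ has polynomial
$\prod_{\alpha\in\Phi_\mu^+}\alpha^\vee$. So $S(\lambda)$ is nonempty if
$\mu$ is singular.

Suppose that $\mu$ is regular and $\mu_\alpha\in\Z_{<0}$ for some
$\alpha\notin\Phi_L$. We claim that $\Re\lambda_\alpha<0$. Otherwise
$k=(\rho_L)_\alpha$ is negative. Consider the coroots that have the same
restriction to $\fc$ as $\alpha^\vee$. Their root spaces in the Langlands
dual Lie algebra form a module over a principal $\mathfrak{sl}_2$ of the dual
Levi. So $\rho_L$ takes all the values $k,k+1,\dots,-k$ on these coroots.
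Since $\lambda_\alpha+k<0<\lambda_\alpha-k$, one of them vanishes on $\mu$.
This contradiction proves the claim.

Hence a regular $\mu$ satisfies the condition for $P^+$, and $S(\lambda)$ is
empty. If a regular $\mu$ violates the condition at $\alpha\in\Phi_P$, put
$K=K(\alpha)$. The polynomial of the maximal ideal of $A^K_\nu$ has degree
greater than $|\Phi_L^+|$, so this ideal is nonzero. The polynomial does not
vanish at $\mu$. By \eqref{partial} and the claim, $0\in E_P(\lambda)$.
\end{proof}

For $\alpha\notin\Phi_L$ let $Y_\alpha=\Ind_{K(\alpha)}\{0\}$. This is the
closure of a Richardson orbit.

\begin{cor}\label{small}
Suppose that $L=H$, or that $\g$ is simply laced and $L$ has semisimple rank
one. Then $S(\lambda)$ is the union of the $Y_\alpha$ with $\mu_\alpha=0$.
Localization holds for $(P,e,\lambda)$ if and only if
\[
\mu_\alpha\notin\Z_{\le0}\quad\text{for all }\alpha\in\Phi_P
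\text{ with }e\in Y_\alpha .
\]
\end{cor}

\begin{proof}
Here $|(\rho_L)_\alpha|\le\frac12$ for $\alpha\notin\Phi_L$. So $\mu$ is
nonnegative on the integral coroots that are positive for $P^+$. By (G3),
$q_J(\mu)=0$ exactly when $\tau(J)$ contains a simple root $\gamma$ of
$\Phi_\mu$ with $\mu_\gamma=0$.

For such a $\gamma$, the set $\Pi_L\cup\{\gamma\}$ is a base for the roots of
$K=K(\gamma)$. If $\tau(J)$ contains this set, then $q_J$ is anti-invariant
under $W_K$. A Springer representation containing the sign representation of
$W_K$ belongs to an orbit in $Y_\gamma$ \cite{BM}, so $Z(J)\subset Y_\gamma$.
The polynomial $\prod_{\alpha\in\Phi_K^+}\alpha^\vee$ generates a special
representation of $W_\mu$. By (G2) and (G3) it is proportional to one of
these $q_J$, and its degree shows that $Z(J)=Y_\gamma$ for that $J$. Thus
$S(\lambda)$ is the union of these $Y_\gamma$.

Now let $\alpha$ be any root that is positive for $P^+$ and has
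$\mu_\alpha=0$. It is a sum of simple roots $\gamma$ as above. If all of them
are orthogonal to $\Pi_L$, then $\alpha$ is conjugate to one of them by an
element fixing $\Pi_L$. Otherwise $K(\alpha)$ and some $K(\gamma)$ are of
type $A_2$ in the same simple factor, and so they are conjugate. In both
cases $Y_\alpha=Y_\gamma$ for some $\gamma$. This proves the formula for
$S(\lambda)$.

Each $K/(P\cap K)$ is $\mathbb P^1$ or $\mathbb P^2$. By \eqref{partial},
$\partial_K(\lambda)=\{0\}$ if $\mu$ is integral and regular on $\Phi_K$, and
$\partial_K(\lambda)$ is empty otherwise. So $K$ contributes to
$E_P(\lambda)$ exactly when $\mu_\alpha\in\Z_{<0}$ for all
$\alpha\in\Phi_K\cap\Phi_P$. For $\mathbb P^2$ the two values $\mu_\alpha$
differ by $1$. Hence $E_P(\lambda)\cup S(\lambda)$ is the union of the
$Y_\alpha$ with $\alpha\in\Phi_P$ and $\mu_\alpha\in\Z_{\le0}$.
\end{proof}

When $\g$ is simple and $P=B$, every $Y_\alpha$ is the closure of the
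subregular orbit. So for non-regular $e$ the theorem of \cite{DK} holds
precisely in the regular dominant range. For other parabolics the range
depends on $e$ more finely.

\begin{example}
Let $G=\operatorname{Spin}_7$, and let $G/P$ be the five-dimensional quadric.
In the usual coordinates $\lambda=(t,0,0)$ and $\mu=(t,\frac32,\frac12)$. If
$2t\notin\Z$, then $A_\nu$ is simple. Otherwise (G2)--(G4) show that it has
exactly one nonzero prime ideal $J$.
\begin{itemize}
\item If $t\in\Z$, then $Z(J)$ is the closure of the minimal orbit, and
$q_J(\mu)$ is proportional to $t$.
\item If $t\in\frac12+\Z$, then $Z(J)=\{0\}$, and $q_J(\mu)$ is proportional
to $t(t^2-\frac14)(t^2-\frac94)$.
\end{itemize}
So for $e=0$ localization fails exactly for $t\in\Z_{\le0}$ and
$t\in\frac32+\Z_{\le0}$. For $e$ in the minimal orbit it fails only for
$t\in\Z_{\le0}$.
\end{example}

\begin{rem}
By Corollary \ref{zero}, $S(\lambda)$ is empty outside the finitely many
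hyperplanes $(\lambda+\rho_L)_\alpha=0$. The conjectures of \cite{L2} predict
more, namely that $S(\lambda)$, like $E_P(\lambda)$, is the union of the sets
induced from its analogues for the walls. Theorem \ref{main} turns this into
a question about the zeros of Goldie rank polynomials on $\rho_L+\fc$. We do
not answer that question in general.
\end{rem}

\end{document}
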